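\documentclass[12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\bbE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cO}{\mathcal{O}}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\hgt}{ht}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
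\newtheorem{question}[theorem]{Question}

\title[Potential density for lines on cubic hypersurfaces]{Potential Density for Lines and Pairs of Skew Lines on Every Smooth Cubic Hypersurface of Dimension at Least Four}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a smooth cubic hypersurface of dimension at least three over a number field. We prove that rational points are potentially dense on its Fano variety of lines, and on its Hilbert scheme of a pair of skew lines, if and only if $\dim(X)\ge 4$. For cubic fourfolds, this removes the genericity hypothesis from a theorem of Amerik and Voisin. It also gives potential density for all Lehn--Lehn--Sorger--van Straten eightfolds and all intermediate Jacobian fibrations of smooth cubic fourfolds over number fields.
\end{abstract}

\maketitle

\section{Introduction}

Rational points on a variety $V$ over a number field are \textit{potentially dense} if $V(K)$ is Zariski dense for some finite extension $K$ of the ground field. Lines in $\bbP^n$ give an easy example, because the Grassmannian is rational. So do pairs of skew lines, whose Hilbert scheme \cite{CCN} is birational to the symmetric square of the Grassmannian.

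The question becomes much harder when the lines are required to lie on a hypersurface. The lines on a smooth cubic fourfold form a hyperk\"ahler fourfold \cite{BD}. It is not uniruled, and in general it has no fibration in abelian varieties. Nevertheless, Amerik and Voisin proved the following.

\begin{theorem}[\cite{AV}]\label{thm_AV}
There is a Zariski dense set of cubic fourfolds over number fields whose varieties of lines have Picard number one and potentially dense rational points.
\end{theorem}

Their cubics are generic in a Galois-theoretic sense and are produced by Hilbert's irreducibility theorem. In this paper we prove potential density for every smooth cubic fourfold, and we settle the question in the other dimensions.

\subsection{Cubic hypersurfaces}
Let $X\subseteq\bbP^n$ be a smooth cubic hypersurface with $n\ge4$, and let $F$ be its Fano variety of lines. Zhang \cite{Zhang} studied the component $H(X)$ of $\Hilb^{2t+2}(X)$ whose general point is a pair of skew lines. It is birational to $\Sym^2F$. Pairs of skew lines are of interest because they sweep out the theta divisor of a cubic threefold \cite{CG}, and because, once ordered, they dominate the hyperk\"ahler eightfold of a cubic fourfold \cite{Voi16}. Our main result concerns the arithmetic of these spaces.

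\begin{theorem}\label{thm_main}
Let $X$ be a smooth cubic hypersurface over a number field, with $\dim(X)\ge3$. The following are equivalent:
\begin{enumerate}
\item rational points are potentially dense on $F$;
\item rational points are potentially dense on $H(X)$;
\item $\dim(X)\ge4$.
\end{enumerate}
\end{theorem}

Smoothness is the only hypothesis. A cubic fourfold may be special in the sense of Hassett \cite{Has}. It may contain planes, Eckardt points, or the higher triple lines that make $H(X)$ singular \cite{Zhang}. The failure in dimension three follows at once from Faltings's theorem, and we reduce dimensions five and higher to dimension four. So the essential case is that of fourfolds.

\subsection{Voisin's self-map}
Let $X$ be a cubic fourfold. Along a general line $L\subseteq X$ there is a unique tangent plane, which cuts $X$ in $2L+L'$. Voisin \cite{Voi04} introduced the rational map
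$$\varphi:F\dashrightarrow F,\qquad L\mapsto L'.$$
It is defined over the ground field, so it propagates rational points. Since rational points are potentially dense on abelian varieties, the fourfold case of Theorem \ref{thm_main} follows from the next statement.

\begin{theorem}\label{thm_orbit}
Let $X$ be any smooth cubic fourfold over $\Qbar$. There is a surface $\Sigma\subseteq F$, defined over $\Qbar$ and dominated by an abelian surface, such that all its iterates $\varphi^k(\Sigma)$ are defined and their union is Zariski dense in $F$.
\end{theorem}

This has consequences for the other hyperk\"ahler varieties attached to $X$.

\begin{corollary}\label{cor_HK}
Rational points are potentially dense on the following varieties:
\begin{enumerate}
\item the eightfold $Z$ of \cite{LLSvS}, for every smooth cubic fourfold over a number field that contains no plane over $\Qbar$;
\item the intermediate Jacobian fibration of \cite{LSV,Sacca}, a tenfold of O'Grady type, for every smooth cubic fourfold over a number field;
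\item the Hilbert square $S^{[2]}$ of a K3 surface over a number field, whenever $S^{[2]}_\C$ is birational to the variety of lines of a smooth cubic fourfold.
\end{enumerate}
\end{corollary}

The hypothesis in (3) holds for a general K3 surface of degree $2(k^2+k+1)$, for each $k\ge2$ \cite{BD,Has}.

\subsection{Strategy of the proof}
The general plan is that of \cite{AV}. The fourfold $F$ is covered by Lagrangian surfaces $\Sigma$ dominated by abelian surfaces. If the iterates of $\Sigma$ are not dense, their closure contains a periodic surface or threefold $W$. The difficulty is that $\Sigma$ must be chosen over the countable field $\Qbar$, while there may be countably many such $W$. Amerik and Voisin use $\ell$-adic Abel--Jacobi invariants against periodic surfaces, and a case analysis by Kodaira dimension against periodic threefolds. We use both tools. Their argument also relies on the genericity of $X$, and we replace this by a comparison of two growth rates.

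A curve $C\subseteq F$ over $\Qbar$ has an Abel--Jacobi invariant $e(C)$. It is an extension of Galois modules, of the transcendental part of $H^2(F)$ by $H^1$ of the normalization of $C$. Call a Lagrangian surface \textit{nondegenerate} if $e(C)\neq0$ for all but finitely many of its curves. The core of the paper is a bound on the first dynamical degree $\lambda_1$ that holds for every $X$.

\begin{proposition}[cf. Propositions \ref{prop_surface} and \ref{prop_threefold}]\label{prop_key}
Let $W\subsetneq F$ be an irreducible subvariety that is periodic under $\varphi$ with period $r$. If $W$ is the closure of a union of nondegenerate surfaces, then
$$\lambda_1(\varphi^r|_W)\le 4^r.$$
\end{proposition}

The number $4$ appears because $\varphi$ multiplies both the symplectic form and the Abel--Jacobi invariants by $-2$. For a threefold $W$ violating the bound, we apply the first fact transversally to the characteristic foliation and the second along its leaves. Each contributes a factor $4^r$ to the degree of $\varphi^r|_W$. Then $W$ is a totally invariant divisor, and $F$ has none.

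On the other hand, $\lambda_1(\varphi)=7$. Following Matsuzawa and Xie \cite{MX}, we find an algebraic point along whose orbit heights grow at a rate greater than $4$. We show that it can be chosen on a nondegenerate surface $\Sigma$. Heights on $W$ cannot grow faster than its dynamical degree allows, so Proposition \ref{prop_key} forces the iterates of $\Sigma$ to be dense.

\subsection{Relations to other work}
\subsubsection*{Abelian fibrations}
The classical way to produce dense sets of rational points on a symplectic variety is to use a fibration in abelian varieties, as in the work of Hassett and Tschinkel \cite{HT}. For $F$ this requires an isotropic divisor class, which exists only for certain special cubics.

\subsubsection*{Dense orbits}
For a very general complex cubic fourfold, Amerik and Campana \cite{AC} showed that a very general point of $F$ has a Zariski dense orbit. For sufficiently general cubics over $\Qbar$, Amerik, Bogomolov and Rovinsky \cite{ABR} gave a second proof of potential density by $p$-adic linearization at a fixed point. To our knowledge, the case of an arbitrary smooth cubic fourfold was open. We prove that the orbit of a surface is dense, and we leave open the stronger statement predicted by the Zariski dense orbit conjecture.

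\begin{question}
For every smooth cubic fourfold over $\Qbar$, does some point of $F(\Qbar)$ have a Zariski dense orbit under $\varphi$?
\end{question}

\noindent\textbf{Structure of the Paper}. Section \ref{sec_lines} establishes the properties of $\varphi$ and constructs the abelian surfaces, for an arbitrary smooth cubic fourfold. Section \ref{sec_AJ} introduces the Abel--Jacobi invariants and produces nondegenerate surfaces. In Section \ref{sec_heights} we choose the point with fast height growth. Section \ref{sec_periodic} proves Proposition \ref{prop_key}. In Section \ref{sec_main} we deduce the main theorems and their applications.\\

\noindent\textbf{Notations}. We fix an embedding $\Qbar\subseteq\C$ and a prime $\ell$. Varieties are irreducible and defined over $\Qbar$ unless stated otherwise. In Sections \ref{sec_lines}--\ref{sec_periodic}, $X$ is a smooth cubic fourfold.
\begin{itemize}
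\item $h=c_1(\cO_F(1))$, the Pl\"ucker class, and $\hgt\ge0$, the logarithmic Weil height in the Pl\"ucker embedding
\item $\sigma$, the symplectic form of $F$
\item $T\subseteq H^2(F,\Q)$, the orthogonal complement of the N\'eron--Severi group
\item $H^i(V)$ without coefficients, \'etale cohomology with coefficients in $\Q_\ell$
\item $\deg(g)$ and $\lambda_i(g)$, the topological degree and the $i$-th dynamical degree of a dominant rational self-map $g$
\end{itemize}

\section{Lines on Cubic Fourfolds}\label{sec_lines}

The results of this section are known for a general cubic fourfold \cite{Voi04,Ame09,AV}. We check that they hold, in the form we need, for every smooth one.

\subsection{The self-map}
Let $\mathcal S$ and $\mathcal Q$ be the tautological subbundle and quotient bundle on $F$. The differential of the cubic equation gives a map $\mathcal Q\to\Sym^2\mathcal S^*$. A line is of the \textit{first type} if this map is surjective at it. The kernel then defines the unique plane tangent to $X$ along the line.

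Let $U\subseteq F$ be the set of lines of the first type that lie in no plane contained in $X$. The lines not of the first type form a locus of dimension at most two \cite[Cor. 7.6]{CG}, and $X$ contains finitely many planes. Hence $F\setminus U$ has codimension at least two. The map $\varphi:U\to F$ is a morphism. For $k\ge1$, let $U_k$ be the open set of points $x$ with $x,\varphi(x),\ldots,\varphi^{k-1}(x)\in U$. If a subvariety $W$ meets $U_k$, we write $\varphi^k(W)$ for the closure of the image of $W\cap U_k$.

\begin{proposition}\label{prop_phi}
The following hold.
\begin{enumerate}
\item $\varphi^*\cO_F(1)\cong\cO_U(7)$.
\item On $H^2(F,\Q)=H^2(U,\Q)$, the map $\varphi^*$ acts by $-2$ on $h^\perp$.
\item $\varphi^*\sigma=-2\sigma$, the morphism $\varphi:U\to F$ is \'etale, and $\deg(\varphi)=16$.
\item $F\setminus U_k$ has codimension at least two for all $k$, and $\lambda_1(\varphi)=7$.
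\end{enumerate}
\end{proposition}
\begin{proof}
On $U$, the kernel $\mathcal N$ of $\mathcal Q\to\Sym^2\mathcal S^*$ is a line bundle of class $h-3h=-2h$. The bundle $\mathcal P$ of tangent planes is an extension of $\mathcal N$ by $\mathcal S$, so $c_1(\mathcal P)=-3h$. The residual line is cut out by a surjection $\mathcal P\to\mathcal N^{-2}$, whose kernel is $\varphi^*\mathcal S$. Thus $c_1(\varphi^*\mathcal S)=-3h-4h$ in $\operatorname{Pic}(U)$, which is (1).

By \cite{BD}, the universal line identifies $H^4_{\mathrm{prim}}(X,\Q)$ with $h^\perp$. The family of cycles $2L+\varphi(L)$ is the restriction of a cycle on $U\times\bbP^5$, so it acts as zero on $H^4_{\mathrm{prim}}(X,\Q)$. This gives (2). The form $\varphi^*\sigma$ extends to $F$ and is cohomologous to $-2\sigma$, so it equals $-2\sigma$. Hence $\varphi$ is \'etale, and integrating $\sigma^2\bar\sigma^2$ gives the degree.

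Preimages under an \'etale morphism preserve codimension, which gives the first assertion of (4). It follows that $(\varphi^k)^*h=7^kh$ on $F$, so $\lambda_1(\varphi)=7$.
\end{proof}

\begin{definition}\label{def_periodic}
A subvariety $W\subseteq F$ is \textit{periodic with period $r$} if it meets $U_r$ and $\varphi^r(W)=W$. We do not require $r\ge 1$ to be minimal. In this situation we write
$$g=\varphi^r|_W,\qquad q=(-2)^r.$$
\end{definition}

\begin{lemma}\label{lemma_degree}
If $W$ is a periodic divisor, then $\deg(g)<q^4$. Also, every $\varphi$-invariant rational function on $F$ is constant.
\end{lemma}
\begin{proof}
The eigenvalues of $(\varphi^r)^*$ on $H^2(F,\Q)$ are $7^r$ and $(-2)^r$. So no nonzero effective divisor $D$ satisfies $(\varphi^r)^*D=D$. Applying this to the divisor of zeros of an invariant function proves the second claim.

The \'etale morphism $\varphi^r:U_r\to F$ has generic degree $16^r=q^4$, so its geometric fibers have at most $q^4$ points. Thus $\deg(g)\le q^4$. If equality held, the whole fiber over the generic point of $W$ would lie in $W$. By \'etaleness we would get $(\varphi^r)^*W=W$, which is impossible.
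\end{proof}

\subsection{Abelian surfaces}
A surface in $F$ is \textit{Lagrangian} if $\sigma$ vanishes on its smooth locus. The lines in a hyperplane section of $X$ form a Lagrangian surface \cite{Voi92}. On a general cubic fourfold, the hyperplane sections with three nodes form a two-dimensional family, and their surfaces of lines sweep out $F$. Each of these surfaces is birational to the symmetric square of a curve of genus two, namely the normalization of the curve of lines through a node \cite{Voi04,AV}. For a special cubic, we take limits of these surfaces.

\begin{proposition}\label{prop_family}
There are a smooth variety $B$, an abelian scheme $\cA\to B$ of relative dimension two, and a dominant rational map $\pi:\cA\dashrightarrow F$ that maps a general fiber generically finitely onto a Lagrangian surface.
\end{proposition}
\begin{proof}
Let $\Bbbk$ be an algebraic closure of $\Qbar(F)$, and let $\xi\in F(\Bbbk)$ be the generic point. It suffices to find a Lagrangian surface $\Sigma\subseteq F_\Bbbk$ that contains $\xi$ and is dominated by an abelian surface. We can then spread it out over a $\Qbar$-variety $B$.

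The variety of pairs consisting of a cubic fourfold and a line on it is smooth and irreducible. So we can lift $(X_\Bbbk,\xi)$ to $R=\Bbbk[[t]]$ in such a way that the generic fiber is the generic pair. Let $\mathcal F$ be the relative variety of lines over $R$. After a finite extension of $R$, there are a regular semistable curve $\mathcal C/R$ of genus two and a symmetric rational map
$$\psi:\mathcal C\times_R\mathcal C\dashrightarrow\mathcal F$$
whose generic fiber dominates a Lagrangian surface containing the lifted line. The closure of this surface in $\mathcal F$ has a special fiber of pure dimension two that contains $\xi$. Let $\Sigma$ be a component through $\xi$. Since $F$ is not uniruled, no rational curve passes through $\xi$, so $\Sigma$ is not uniruled.

Some component $D$ of the special fiber of the normalized graph of $\psi$ dominates $\Sigma$, and $D$ is not uniruled either. The singularities of $\mathcal C\times_R\mathcal C$ are ordinary double points, resolved with exceptional divisors $\bbP^1\times\bbP^1$. Exceptional divisors over a regular scheme are ruled \cite[VI.1.2]{Kollar}. Therefore $D$ is the strict transform of a product $C_1\times C_2$ of irrational components of the special fiber of $\mathcal C$.

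Either both $C_i$ have geometric genus one, or $C_1=C_2$ has genus two. In the latter case $\psi|_D$ factors through $\Sym^2C_1$. In both cases $\Sigma$ is dominated by an abelian surface. Finally, $\mathcal C\times_R\mathcal C$ is smooth over $R$ at the generic point of $D$. The pullback of the relative symplectic form vanishes on the generic fiber, hence on $D$. So $\Sigma$ is Lagrangian.
\end{proof}

We fix such a family. After resolving $\pi$ and shrinking $B$, we obtain a smooth projective morphism and a dominant morphism
\begin{equation}\label{eqn_family}
f:\cV\to B,\qquad \pi:\cV\to F.
\end{equation}
For every $b$, the fiber $V_b$ has a birational morphism to the abelian surface $A_b$, and $\Sigma_b:=\pi(V_b)$ is a Lagrangian surface.

\section{Abel--Jacobi Invariants}\label{sec_AJ}

In this section we show that many of the surfaces $\Sigma_b$ with $b\in B(\Qbar)$ are nondegenerate. The specialization method goes back to Terasoma \cite{Ter}, and it was applied to these surfaces in \cite{AV}.

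\subsection{The extension class}
The Hodge structure $T$ is irreducible and contains $\sigma$ in its complexification. Hence a morphism of mixed Hodge structures with source $T$ is zero as soon as it kills $\sigma$. The space $T_\ell=T\otimes\Q_\ell\subseteq H^2(F)$ is a representation of the Galois group $G_K$ of any sufficiently large number field $K$. For another such representation $M$, put
$$\Ext(T_\ell,M)=\varinjlim_K\Ext^1_{G_K}(T_\ell,M).$$

Let $V$ be smooth and projective, and let $\gamma:V\to F$ be a morphism with $\gamma^*\sigma=0$. Then $\gamma^*T=0$. Since $H^1(F)=0$, the relative cohomology of $\gamma$ sits in an exact sequence
$$0\to H^1(V)\to H^2(F,V)\to H^2(F)\to H^2(V).$$
The preimage of $T_\ell$ defines a class
$$e(\gamma)\in\Ext(T_\ell,H^1(V)).$$
It is functorial in $V$. As $H^1(V)$ is a birational invariant, the definition extends to rational maps. For a curve $C\subseteq F$, we write $e(C)$ for the class of its normalization. For a nonconstant map of smooth projective curves, the pullback on $H^1$ is split injective. So the vanishing of $e$ is unaffected by passing to a cover of $C$.

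We also need the construction in families. Let $f:\cV\to B$ be any smooth projective family over a smooth base, and let $\gamma:\cV\to F$ be a morphism such that $\gamma^*\sigma$ vanishes on the fibers. Over a number field of definition, the extensions above are the stalks of an extension of lisse sheaves
\begin{equation}\label{eqn_E}
0\to R^1f_*\Q_\ell\to\bbE\to T_\ell\to0.
\end{equation}
Up to sign, its class as an extension of local systems on $B(\C)$ is the Leray component of $\gamma^*$,
\begin{equation}\label{eqn_Leray}
T\to H^1(B(\C),R^1f_*\Q).
\end{equation}

\begin{lemma}\label{lemma_e}
The invariant $e$ has the following properties.
\begin{enumerate}
\item If the image of $\gamma$ meets $U$, then $e(\varphi\circ\gamma)=-2e(\gamma)$.
\item Let $S$ be a smooth projective surface and $C$ a smooth projective curve. Let $\gamma:S\times C\dashrightarrow F$ be a rational map such that $\gamma^*\sigma$ is pulled back from $S$. Then $e(\gamma|_{\{s\}\times C})\in\Ext(T_\ell,H^1(C))$ is the same for all $\Qbar$-points $s$ of a dense open subset of $S$.
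\end{enumerate}
\end{lemma}
\begin{proof}
(1) Choose a resolution $\tau:\tilde F\to F$ of $\varphi$ that is an isomorphism over $U$, and let $\tilde\varphi:\tilde F\to F$ be the induced morphism. Then $H^1(\tilde F)=0$. Moreover $\tilde\varphi^*=-2\tau^*$ on $T$, because this holds on $\sigma$. After blowing up $V$, lift $\gamma$ to $\tilde F$. The classes $e(\gamma)$ and $e(\varphi\circ\gamma)$ are the pullbacks of the extension $H^2(\tilde F,V)$ along $\tau^*$ and $\tilde\varphi^*$, respectively.

(2) There is a dense open $S^\circ\subseteq S$ such that $\gamma$ is a morphism on $S^\circ\times C$. For this family, \eqref{eqn_Leray} is the K\"unneth component $T\to H^1(S^\circ,\Q)\otimes H^1(C,\Q)$. It kills $\sigma$, so it is zero. Thus the sheaves in \eqref{eqn_E} are geometrically constant, and the whole sequence is pulled back from the ground field.
\end{proof}

\begin{definition}
A Lagrangian surface $\Sigma\subseteq F$ is \textit{nondegenerate} if $e(C)\ne0$ for all but finitely many curves $C\subseteq\Sigma$ defined over $\Qbar$.
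\end{definition}

\begin{corollary}\label{cor_iterate}
If $\Sigma$ is nondegenerate and meets $U$, then $\varphi(\Sigma)$ is a nondegenerate surface.
\end{corollary}
\begin{proof}
It is a Lagrangian surface by Proposition \ref{prop_phi}(3). All but finitely many of its curves are images of curves in $\Sigma$ that meet $U$, so Lemma \ref{lemma_e}(1) applies.
\end{proof}

\subsection{Galois generic surfaces}
Return to the family \eqref{eqn_family}, and choose a number field $K$ over which it and the sheaf $\bbE$ are defined. Let $G$ be the image of the monodromy representation of $\pi_1(B_K)$ on $\bbE$. It is a compact $\ell$-adic Lie group. A point $b\in B(\Qbar)$ is \textit{Galois generic} if the image of $G_{K(b)}$ in $G$ is open. Enlarging $K$ does not affect this notion.

\begin{proposition}\label{prop_nondeg}
If $b$ is Galois generic, then $\Sigma_b$ is nondegenerate.
\end{proposition}
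\begin{proof}
It is enough to show that $e(\pi|_C)\neq0$ whenever $C$ is the normalization of a curve in $V_b$ that is not contracted in $A_b$. Suppose $e(\pi|_C)=0$, and let $A'\ne0$ be the image of the Jacobian of $C$ in $A_b$. By Poincar\'e reducibility, $H^1(A')\to H^1(C)$ is split injective. So $e(\pi|_{V_b})$ maps to zero in $\Ext(T_\ell,H^1(A'))$. Choose an endomorphism $p$ of $A_b$ with image $A'$. Then $p^*e(\pi|_{V_b})=0$.

Since $b$ is Galois generic, $p^*$ commutes with an open subgroup of $G$. Similarly, a splitting of the pushout of $\bbE_b$ along $p^*$ is invariant under an open subgroup of $G$. Both are therefore invariant under a subgroup of finite index in $\pi_1(B(\C))$. We now work over $\C$ and replace $B$ by the corresponding cover. By the theorem of the fixed part, $p$ extends to a nonzero endomorphism of $\cA/B$ \cite[4.1.3, 4.4.3]{Del}. The splitting says that $p^*$ kills the image of \eqref{eqn_Leray}.

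Let $\omega=\pi^*\sigma$, a holomorphic form on $\cA$, and let $z:\cA\to\cA$ be the zero endomorphism. The class of $\omega$ vanishes on the fibers. By the previous paragraph, the class of $p^*\omega$ is pulled back from $B$. Hence
$$[p^*\omega]=z^*[p^*\omega]=[z^*\omega].$$
Both forms extend holomorphically to a smooth compactification of $\cA$, so $p^*\omega=z^*\omega$ as forms.

Take a general $t\in B(\C)$ and an invariant vector field $w$ on $A_t$ with $w'=dp(w)\neq0$. Since $\omega$ vanishes on $A_t$, the contraction $\iota_{w'}\omega$ is a regular function on $A_t$ with values in $T_t^*B$. It is therefore constant. Contracting $p^*\omega=z^*\omega$ with $w$ shows that it is zero. But at a general point of $A_t$, the differential $d\pi$ is surjective and $d\pi(w')\ne0$. This contradicts the nondegeneracy of $\sigma$.
\end{proof}

Galois generic points are supplied by the following lemma of Serre.

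\begin{lemma}[cf. {\cite[\S9.6, \S10.6]{Serre}}]\label{lemma_Serre}
Let $V$ be a smooth geometrically connected variety of positive dimension over a number field $K$, and let $\rho$ be a continuous $\ell$-adic representation of $\pi_1(V)$. Let $v$ be a finite place, and let $\Omega\subseteq V(K_v)$ be nonempty and open. Then $V$ has infinitely many closed points $a$ of bounded degree such that
\begin{itemize}
\item $G_{K(a)}$ surjects onto $\im(\rho)$, and
\item $a$ lies in $\Omega$ under some $K$-embedding $K(a)\to K_v$.
\end{itemize}
\end{lemma}
\begin{proof}
The Frattini subgroup of $\im(\rho)$ is open. Let $V'\to V$ be the corresponding connected finite cover. The first condition holds whenever the fiber of $V'$ over $a$ is connected. As $\Omega$ is Zariski dense, we may shrink $V$ so that it is finite \'etale over an open subset of an affine space. The image of $\Omega$ is open. By Hilbert's irreducibility theorem, it contains infinitely many $K$-points whose fiber in $V'$ is connected. Their fibers in $V$ are the required points.
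\end{proof}

\section{Heights along an Orbit}\label{sec_heights}

Matsuzawa and Xie \cite{MX} proved that the growth rate of heights along an orbit can be made arbitrarily close to the first dynamical degree. We need such an orbit to start on a surface $\Sigma_b$ with $b$ Galois generic, so we carry out their construction with this extra condition.

\subsection{A recursive inequality}
The next lemma is a consequence of an inequality of Xie \cite{Xie}. We recall the argument.

\begin{lemma}\label{lemma_recursion}
There are real numbers $4<\beta<7$, $0<\beta'<7$ and $c>0$, an integer $m\ge1$, and a dense open $F^\circ\subseteq U_{2m}$ such that the function
$$D(x)=\hgt(\varphi^m(x))-\beta'^{\,m}\hgt(x)$$
satisfies $D(\varphi^m(x))\ge\beta^mD(x)-c$ for all $x\in F^\circ(\Qbar)$.
\end{lemma}
\begin{proof}
Write $\lambda_i=\lambda_i(\varphi)$ and $\mu_i=\lambda_i/\lambda_{i-1}$. By log-concavity of dynamical degrees, $7=\mu_1\ge\mu_2\ge\mu_3\ge\mu_4$. Their product is $16$, so there is $j\le3$ with $7=\mu_j>\mu_{j+1}$. Choose $\beta$ with $\max(4,\mu_{j+1})<\beta<7$, and put $\beta'=\mu_j\mu_{j+1}/\beta<7$.

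On a common resolution of $\varphi^m$ and $\varphi^{2m}$, let $h_0,h_m,h_{2m}$ be the nef pullbacks of $h$ under the identity, $\varphi^m$ and $\varphi^{2m}$. Put $d_i(m)=h_m^i\cdot h_0^{4-i}$, so that $d_i(m)^{1/m}\to\lambda_i$. We apply Siu's inequality in higher codimension \cite{Dang} to $h_{2m}^i$ and $h_m^i$. For $0\le i\le3$ it gives
$$h_{2m}^i\cdot h_m\cdot h_0^{3-i}\le c_1\,\frac{h_{2m}^i\cdot h_m^{4-i}}{h_m^4}\,\bigl(h_m^{i+1}\cdot h_0^{3-i}\bigr)=c_2\,d_i(m)\,d_{i+1}(m),$$
with $c_1,c_2$ independent of $m$. Set $\nu=\mu_j\mu_{j+1}=\beta\beta'$ and $M=h_{2m}+\nu^mh_0$. Then
$$\liminf_m\,(M^4)^{1/m}\ge\nu^{4-j}\lambda_j^2,$$
$$\limsup_m\,(M^3\cdot h_m)^{1/m}\le\max_{0\le i\le3}\nu^{3-i}\lambda_i\lambda_{i+1}=\nu^{3-j}\lambda_j\lambda_{j+1}.$$
The ratio of the two bounds is $\mu_j=7$. So for large $m$ we have $M^4>4(\beta^m+\beta'^{\,m})\,M^3\cdot h_m$. By Siu's bigness criterion,
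$$h_{2m}-(\beta^m+\beta'^{\,m})h_m+\beta^m\beta'^{\,m}h_0$$
is big. The height attached to a big class is bounded below on a dense open set, and this is the claimed inequality.
\end{proof}

\subsection{The starting point}

\begin{proposition}\label{prop_point}
There are a Galois generic $b\in B(\Qbar)$, a point $x\in\Sigma_b(\Qbar)$ lying in every $U_k$, and $\delta>0$ such that
$$\hgt(\varphi^{mk}(x))\ge\delta\beta^{mk}\qquad\text{for all }k\ge1.$$
\end{proposition}
\begin{proof}
Shrink $F^\circ$ so that $\cV^\circ=\pi^{-1}(F^\circ)\to F^\circ$ is smooth and surjective. We choose the point in three steps.

First we keep the orbit inside $F^\circ$, as in \cite{Ame11}. Spread everything out over a ring of integers with finitely many primes inverted, and reduce modulo a sufficiently general prime. By Hrushovski's theorem \cite{Hru,Var}, a dominant rational self-map over $\overline{\mathbb F}_p$ has a periodic point whose orbit lies in any given dense open subset of its domain. Take such a point for the reduction of $F^\circ$, and lift it to a point $\bar a$ of the reduction of $\cV^\circ$. After enlarging $K$, the point $\bar a$ is rational over the residue field of a place $v$. Let $\Omega\subseteq\cV^\circ(K_v)$ be its residue disc. It is nonempty and open, and the forward orbit of every point of $\pi(\Omega)$ stays in $F^\circ$.

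Next we find a curve containing many suitable points. Apply Lemma \ref{lemma_Serre} to $\cV^\circ$, the sheaf $f^*\bbE$ and $\Omega$. The monodromy group of $f^*\bbE$ is $G$, since $f$ has connected fibers. We obtain a point $a_0\in\Omega$ whose Galois group surjects onto $G$. Replace $K$ by $K(a_0)\subseteq K_v$. Since $F\setminus U_m$ has codimension at least two, there is a smooth \textit{projective} curve $\Gamma\subseteq U_m$ over $K$ through $\pi(a_0)$. Choose a smooth locally closed curve $\Gamma'\subseteq\cV^\circ$ over $K$ that passes through $a_0$ and dominates $\Gamma$. It is geometrically connected, and $\pi_1(\Gamma')$ surjects onto $G$, because it contains $a_0$. A second application of Lemma \ref{lemma_Serre} gives infinitely many points $a\in\Gamma'$ of bounded degree that lie in $\Omega$ and have $f(a)$ Galois generic.

Finally we take $a$ of large height. By Northcott's theorem, the heights of the points $x=\pi(a)\in\Gamma$ are unbounded. On the projective curve $\Gamma$, Proposition \ref{prop_phi}(1) gives $\hgt\circ\varphi^m=7^m\hgt+O(1)$. Since $\beta'<7$, we can choose $a$ so that
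$$\epsilon:=D(x)-\frac{c}{\beta^m-1}>0.$$
The orbit of $x$ stays in $F^\circ$, so Lemma \ref{lemma_recursion} gives by induction
$$\hgt(\varphi^{m(k+1)}(x))\ge D(\varphi^{mk}(x))\ge\epsilon\beta^{mk}+\frac{c}{\beta^m-1}.$$
Take $b=f(a)$ and $\delta=\epsilon\beta^{-m}$.
\end{proof}

\section{Periodic Subvarieties}\label{sec_periodic}

In this section we prove Proposition \ref{prop_key}. We keep the notation $W,g,q$ of Definition \ref{def_periodic}, so the goal is $\lambda_1(g)\le q^2$. We may always replace $r$ by a multiple.

We use the product formula for dynamical degrees \cite{DN} in the following cases. Suppose $g$ covers a self-map $g'$ under a dominant rational map.
\begin{itemize}
\item If the map is generically finite, then $g$ and $g'$ have the same $\lambda_1$ and the same degree.
\item If its fibers are curves, then $\lambda_1(g)=\max(\lambda_1(g'),\deg(g)/\deg(g'))$.
\item If its general fibers are irreducible and $g'$ is the identity, then $\lambda_1(g)$ and $\deg(g)$ can be computed on a very general complex fiber.
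\end{itemize}

Let $g$ be a dominant rational self-map of a smooth projective variety $V$, and let $u$ be the linear part of the induced map on $\Alb(V)$. We set
$$J_q(V)=\Alb(V)/\im(u-q).$$
Then $g$ covers a self-map of $J_q(V)$ with linear part $q$, which multiplies numerical divisor classes by $q^2$. Consequently,
\begin{equation}\label{eqn_Jq}
\text{if $V\to J_q(V)$ is generically finite onto its image, then $\lambda_1(g)=q^2$.}
\end{equation}

\subsection{Surfaces}

\begin{proposition}\label{prop_surface}
If $W$ is a periodic nondegenerate surface, then $\lambda_1(g)=q^2$.
\end{proposition}
\begin{proof}
Let $\gamma:V\to W$ be a resolution. By Lemma \ref{lemma_e}(1), $(u-q)^*e(\gamma)=0$. Put $J'=\im(u-q)$. The map $(u-q)^*$ is the restriction $H^1(V)\to H^1(J')$ followed by a split injection. So $e(\gamma)$ maps to zero in $\Ext(T_\ell,H^1(J'))$, and hence comes from $\Ext(T_\ell,H^1(J_q(V)))$.

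Therefore $e$ vanishes on every curve contracted by $V\to J_q(V)$. Since $W$ is nondegenerate, only finitely many curves are contracted, and \eqref{eqn_Jq} applies.
\end{proof}

\subsection{The characteristic foliation}
For the rest of the section, $W$ is a periodic divisor that is the closure of a union of nondegenerate surfaces.

By a \textit{cover} of $W$ we mean a smooth projective threefold $W'$ with a dominant rational map to $W$, such that an iterate of $g$ lifts to $W'$. After replacing $r$ by a multiple, we denote the lift by $g$ again. Let $\omega$ be the pullback of $\sigma$ to $W'$. It is a nonzero holomorphic two-form, and
\begin{equation}\label{eqn_omega}
g^*\omega=q\,\omega,\qquad \deg(g)<q^4,
\end{equation}
by Proposition \ref{prop_phi} and Lemma \ref{lemma_degree}. Where $\omega\neq0$, its kernel is a foliation of rank one, preserved by $g$. A two-dimensional isotropic subspace of a tangent space contains this kernel. So a surface on which $\omega$ restricts to zero is tangent to the foliation.

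\begin{lemma}\label{lemma_leaves}
Let $W'$ be a cover of $W$. Let $p:W'\dashrightarrow S$ be a dominant rational map to a surface whose general fibers $C_s$ are irreducible and tangent to $\ker\omega$. Then every dense open $S^\circ\subseteq S$ has a $\Qbar$-point $s$ such that the invariant $e$ of $C_s\dashrightarrow F$ is nonzero.
\end{lemma}
\begin{proof}
Choose a dense open $W^\circ\subseteq W'$ on which $\omega\ne0$, the map to $W$ is quasi-finite, and $p$ is a smooth morphism to $S^\circ$ with irreducible fibers. Some surface $\Sigma'\subseteq W^\circ$ dominates a nondegenerate surface. It is tangent to $\ker\omega$, so $p(\Sigma')$ is a curve and $\Sigma'$ contains infinitely many fibers. All but finitely many of them have nonzero invariant.
\end{proof}

The next lemma is where the two sources of the factor $q^2$ are combined.

\begin{lemma}\label{lemma_product}
There is no cover $W'$ of either of the following forms:
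\begin{enumerate}
\item $W'=S\times C$, where $C$ is a curve and $\omega$ is pulled back from $S$;
\item $W'$ is an abelian threefold, $C\subseteq W'$ is an elliptic subgroup, and $\omega$ is pulled back from $S=W'/C$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose $W'$ exists. We identify the fibers of $W'\to S$ with $C$, up to translation in case (2). By Lemma \ref{lemma_e}(2), all fibers over a dense open subset of $S$ have the same invariant $e\in\Ext(T_\ell,H^1(C))$. In case (2) we apply that lemma after pulling back by an isogeny $S_1\times C\to W'$ that restricts to the inclusion on $C$. By Lemma \ref{lemma_leaves}, $e\neq0$.

Since $g$ preserves $\ker\omega$, it covers a self-map $g_S$ of $S$. This map multiplies a nonzero holomorphic two-form by $q$, so $\deg(g_S)=q^2$. For a general $s\in S(\Qbar)$, let $u_s:C\to C$ be the map from the fiber over $s$ to the fiber over $g_S(s)$. By Lemma \ref{lemma_e}(1),
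$$u_s^*e=q\,e.$$
Thus $u_s^*-q$ is not invertible on $H^1(C)$. This excludes genus zero. It also excludes genus at least two, where $u_s$ has finite order. So $C$ is elliptic and $u_s$ has linear part $q$. Then $\deg(g)=\deg(g_S)\deg(u_s)=q^4$, contrary to \eqref{eqn_omega}.
\end{proof}

\subsection{Threefolds}
We now go through the possible Kodaira dimensions. The structure of threefolds with a holomorphic two-form was studied in \cite{CP}, and a case analysis of this kind appears in \cite{AV}.

\begin{proposition}\label{prop_threefold}
If $W$ is a periodic divisor that is the closure of a union of nondegenerate surfaces, then $\lambda_1(g)\le q^2$.
\end{proposition}
\begin{proof}
Suppose that $\lambda_1(g)>q^2$. Let $\tilde W$ be a resolution of $W$.

\smallskip
\noindent\textit{Case 1: $\kappa(\tilde W)=-\infty$.} Then $\tilde W$ is uniruled. The form $\omega\ne0$ is pulled back from the base of the maximal rationally connected fibration. So this base is a surface, and the general fibers are rational curves tangent to $\ker\omega$. Their invariants vanish, contrary to Lemma \ref{lemma_leaves}.

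\smallskip
\noindent\textit{Case 2: $\kappa(\tilde W)=0$.} By the minimal model program and abundance for threefolds, $\tilde W$ is birational to a terminal projective threefold $W_0$ with torsion canonical class. By the decomposition theorem \cite{Druel} and the existence of $\omega$, there is a finite morphism $W_1\to W_0$, \'etale in codimension one, such that $W_1$ is either an abelian threefold or the product of an elliptic curve and a K3 surface with canonical singularities. Since $W_1$ is terminal, its singularities are isolated, so it is smooth. In particular, $\pi_1(W_1)$ is a subgroup of some finite index $N$ in $\Lambda=\pi_1(W_0^{\mathrm{reg}})$.

We claim that $g$ lifts to an \'etale cover of $W_1$. Let $\eta$ be a nowhere vanishing pluricanonical form on $W_0^{\mathrm{reg}}$. Then $g^*\eta$ is a nonzero multiple of $\eta$. As $W_0$ is terminal, $g^*\eta$ would vanish along any divisor contracted by $g$, so there is no such divisor. Hence $g$ restricts to a morphism to $W_0^{\mathrm{reg}}$ outside a subset of codimension at least two, and it induces an endomorphism of $\Lambda$. The intersection of all subgroups of index at most $N$ in $\Lambda$ is normal, has finite index, and is mapped into itself by every endomorphism. So $g$ lifts to the corresponding \'etale cover $W'$ of $W_1$, as claimed.

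If $W'$ is the product of a K3 surface $S$ and an elliptic curve, then $\omega$ is pulled back from $S$, contrary to Lemma \ref{lemma_product}. So $W'$ is an abelian threefold and $g$ is an affine map. The kernel of $\omega$ is a line $\mathfrak l\subseteq\Lie(W')$. Let $A'$ be the smallest abelian subvariety whose Lie algebra contains $\mathfrak l$. There is a surface in $W'$ on which $\omega$ restricts to zero. It is invariant under translation by $\exp(\mathfrak l)$, hence by $A'$. So $\dim A'\le2$, and $\dim A'=2$ by Lemma \ref{lemma_product}.

The linear part of $g$ preserves the flag $\mathfrak l\subseteq\Lie(A')\subseteq\Lie(W')$. Let $\alpha_0,\alpha_1,\alpha_2$ be its eigenvalues on the successive quotients. By \eqref{eqn_omega},
$$\alpha_1\alpha_2=q,\qquad |\alpha_0|^2=\deg(g)/q^2<q^2.$$
The number $|\alpha_2|^2$ is a positive integer, being the degree of an isogeny of the elliptic curve $W'/A'$. So $|\alpha_1|^2=q^2/|\alpha_2|^2$ is rational. It is also an algebraic integer, hence a positive integer. Both numbers are therefore at most $q^2$. Thus $\lambda_1(g)=\max_i|\alpha_i|^2\le q^2$, a contradiction.

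\smallskip
\noindent\textit{Case 3: $\kappa(\tilde W)>0$.} Choose $\tilde W$ so that the Iitaka fibration $p:\tilde W\to P$ is a morphism. By \cite[Thm. A]{NZ}, after passing to an iterate we have $p\circ g=p$. Since $g^*\omega\ne\omega$, the form $\omega$ is not the pullback of a rational form on $P$. In particular, $\dim P\le2$. Let $R$ be a very general complex fiber. It is a curve or a surface with $\kappa(R)=0$.

Suppose first that $\omega|_R=0$. Then $\omega$ has a nonzero component in $H^0(R,\Omega^1_R)\otimes T^*_{p(R)}P$. So $q$ is an eigenvalue of $g^*$ on the one-forms of $R$, and $J_q(R)\neq0$. The map $R\to J_q(R)$ is surjective, since $\kappa(R)=0$. If it is generically finite, then $\lambda_1(g)=q^2$ by \eqref{eqn_Jq}. Otherwise it maps a surface onto an elliptic curve, and
$$\lambda_1(g)=\max\bigl(q^2,\deg(g)/q^2\bigr)=q^2$$
by \eqref{eqn_omega}. Both contradict our assumption.

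So $\omega|_R\ne0$. Then $P$ is a curve, and the minimal models of the general fibers are K3 surfaces or abelian surfaces. The class of $\omega$ gives a flat section spanning their $H^{2,0}$, so the period map is constant. By the local Torelli theorem, the family is isotrivial. A finite base change gives a cover $W'=S\times C$, where $S$ is a K3 or abelian surface and $g$ acts trivially on $C$. If $S$ is a K3 surface, then $\omega$ is pulled back from $S$, contrary to Lemma \ref{lemma_product}.

If $S$ is abelian, write $g(s,t)=(u(s)+\theta(t),t)$, with $u$ an endomorphism of $S$ and $\theta:C\to S$. The two eigenvalues of $u$ on $\Lie(S)$ have product $q$. Since $\lambda_1(g)>q^2$, one has modulus greater than $|q|$ and the other has modulus less than $1$. So neither $1$ nor $q$ is an eigenvalue. As $u-1$ is an isogeny, we may assume $\theta=0$ after a further base change and a translation. The K\"unneth component of $\omega$ in $H^0(\Omega^1_S)\otimes H^0(\Omega^1_C)$ is then killed by $(u^*-q)\otimes1$, so it is zero. Again $\omega$ is pulled back from $S$, contrary to Lemma \ref{lemma_product}.
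\end{proof}

\section{Main Theorems and Applications}\label{sec_main}

\subsection{Cubic fourfolds}
We use the following upper bound, due to Matsuzawa \cite{Mat}; see \cite{JSXZ} for singular varieties. If $g$ is a dominant rational self-map of a projective variety over $\Qbar$, and the forward orbit of a point $y$ lies in the domain of $g$, then for any ample height
\begin{equation}\label{eqn_upper}
\limsup_{k\to\infty}\ \max\bigl(1,\hgt(g^k(y))\bigr)^{1/k}\le\lambda_1(g).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm_orbit}]
Take $b$ and $x$ as in Proposition \ref{prop_point}, and put $\Sigma=\Sigma_b$. This surface is dominated by $A_b$, and it is nondegenerate by Proposition \ref{prop_nondeg}. It contains $x$, so it meets every $U_k$. By Corollary \ref{cor_iterate}, all its iterates $\Sigma^{(k)}=\varphi^k(\Sigma)$ are nondegenerate surfaces.

The closures $Y_N$ of $\bigcup_{k\ge N}\Sigma^{(k)}$ form a decreasing sequence. So they are equal to a fixed closed set $Y$ for large $N$. Suppose $Y\ne F$. Every component of $Y$ meets $U$, and $\varphi(Y\cap U)$ is a dense subset of $Y$. Hence $\varphi$ permutes the components of $Y$.

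Take a large multiple $N$ of $m$, and let $W$ be a component of $Y$ containing $\Sigma^{(N)}$. It is periodic, with a period $r$ that we may take divisible by $m$. It is the closure of a union of some of the $\Sigma^{(k)}$. By Propositions \ref{prop_surface} and \ref{prop_threefold}, $\lambda_1(g)\le4^r$.

The point $y=\varphi^N(x)$ lies on $W$, and Proposition \ref{prop_point} gives $\hgt(g^k(y))\ge\delta\beta^{N+rk}$. By \eqref{eqn_upper}, $\lambda_1(g)\ge\beta^r>4^r$. This contradiction shows that $Y=F$.
\end{proof}

\begin{corollary}\label{cor_fourfold}
Rational points are potentially dense on the variety of lines of every smooth cubic fourfold over a number field.
\end{corollary}
\begin{proof}
Rational points are potentially dense on $A_b$; see \cite[\S3]{HT}. Choose a number field $K$ over which $X$ and $A_b\dashrightarrow\Sigma$ are defined and $A_b(K)$ is dense. Since $\varphi$ is defined over $K$, the $K$-points are dense in each $\Sigma^{(k)}$, hence in $F$.
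\end{proof}

\subsection{Higher dimensions}
In higher dimensions, the planes tangent to $X$ along a line form a projective space. Taking residual lines twice leads from a linear section of dimension four to all of $F$.

\begin{proposition}\label{prop_higher}
Let $X\subseteq\bbP^n$ be a smooth cubic hypersurface with $n\ge6$. Let $X_0=X\cap\bbP^5$ be a smooth linear section of dimension four, with variety of lines $F_0$. Then there is a dominant rational map
$$F_0\times\bbP^{n-5}\times\bbP^{n-5}\dashrightarrow F.$$
\end{proposition}
\begin{proof}
Write $\bbP^5=\bbP(E_0)\subseteq\bbP(E)=\bbP^n$ and $N=E/E_0$. We identify lines and planes with subspaces of $E$. The planes tangent to $X$ along a line $L$ are parameterized by the projectivization of
$$K_L=\ker(E/L\to\Sym^2L^*).$$
Where this map is surjective, they form a $\bbP^{n-5}$-bundle. Consider triples $(L_0,\Pi_0,\Pi_1)$, where $L_0\in F_0$, the plane $\Pi_0$ is tangent to $X$ along $L_0$ with residual line $L_1$, and $\Pi_1$ is tangent along $L_1$ with residual line $L_2$. Over suitable open sets, they form a tower of projective bundles birational to $F_0\times\bbP^{n-5}\times\bbP^{n-5}$. We show that the map sending a triple to $L_2$ has surjective differential at one point.

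Let $\varphi$ be the self-map of $F_0$. Take $L_0$ general and $\Pi_0,\Pi_1\subseteq E_0$, so that $L_i=\varphi^i(L_0)$. The points $p_1=L_0\cap L_1$ and $p_2=L_1\cap L_2$ are distinct. Otherwise the nonconstant rational map $L\mapsto L\cap\varphi(L)$ would be $\varphi$-invariant, contrary to Lemma \ref{lemma_degree}.

A first-order deformation in $E$ of a subspace $\Pi\subseteq E_0$ has a normal part in $\Hom(\Pi,N)$, compatible with restriction to subspaces. Since $L_0$ and $L_1$ are of the first type on $X_0$, the maps $K_{L_i}\to N$ are surjective for $i=0,1$. So if we move $\Pi_i$ and keep $L_i$ fixed, its normal part can be any homomorphism vanishing on $L_i$.

Moving $\Pi_1$ alone, we obtain as normal part of $L_2$ any homomorphism vanishing on $p_2$. Moving $\Pi_0$, we obtain as normal part of $L_1$ any homomorphism vanishing on $p_1$. Its value on $p_2\ne p_1$ is arbitrary, and the normal part of $L_2$ has the same value on $p_2$. Hence the image of the differential surjects onto $\Hom(L_2,N)$. The kernel of $T_{L_2}F\to\Hom(L_2,N)$ is $T_{L_2}F_0$. It also lies in the image, because $\varphi^2$ is \'etale at $L_0$.
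\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
Corollary \ref{cor_fourfold} and Proposition \ref{prop_higher} show that (3) implies (1). Since $F\times F$ dominates $H(X)$, (1) implies (2).

Suppose $\dim(X)=3$. Then $F$ is a surface whose Albanese variety has dimension five \cite{CG}. The image of the sum map $\Sym^2F\to\Alb(F)$ generates $\Alb(F)$ and has dimension at most four. So it is not a translate of an abelian subvariety. By Faltings's theorem \cite{Fal}, its rational points are not potentially dense. The same is then true of $H(X)$, so (2) implies (3).
\end{proof}

\subsection{Other hyperk\"ahler varieties}

\begin{proof}[Proof of Corollary \ref{cor_HK}]
(1) Voisin \cite[Prop. 4.8]{Voi16} constructed a dominant rational map $F\times F\dashrightarrow Z$. Such a map exists over $\Qbar$ by specialization, so Corollary \ref{cor_fourfold} applies.

(2) The tenfold is birational to the family $\mathcal J$ of intermediate Jacobians of the smooth hyperplane sections of $X$. Equivalently, $\mathcal J$ is the family of Albanese varieties of their surfaces of lines. The triples $(L_1,L_2,H)$ consisting of two skew lines and a hyperplane containing them form a variety birational to $F\times F\times\bbP^1$. The difference map sends it dominantly onto the relative theta divisor $\Theta\subseteq\mathcal J$ \cite{CG}. So $\Theta(K)$ is dense in $\Theta$ for some number field $K$. A very general point of a theta divisor generates a Zariski dense subgroup. Hence the images of $\Theta$ under multiplication by the integers have dense union in $\mathcal J$, and $\mathcal J(K)$ is dense.

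(3) By spreading out and specializing, we may assume that the cubic fourfold and the birational map are defined over $\Qbar$. Then Corollary \ref{cor_fourfold} applies.
\end{proof}

\begin{thebibliography}{LLSvS17}

\bibitem[Ame09]{Ame09} E. Amerik, \textit{A computation of invariants of a rational self-map}, Ann. Fac. Sci. Toulouse Math. 18 (2009).

\bibitem[Ame11]{Ame11} E. Amerik, \textit{Existence of non-preperiodic algebraic points for a rational self-map of infinite order}, Math. Res. Lett. 18 (2011).

\bibitem[ABR11]{ABR} E. Amerik, F. Bogomolov and M. Rovinsky, \textit{Remarks on endomorphisms and rational points}, Compos. Math. 147 (2011).

\bibitem[AC08]{AC} E. Amerik and F. Campana, \textit{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e canonique trivial}, Pure Appl. Math. Q. 4 (2008).

\bibitem[AV08]{AV} E. Amerik and C. Voisin, \textit{Potential density of rational points on the variety of lines of a cubic fourfold}, Duke Math. J. 145 (2008).

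\bibitem[BD85]{BD} A. Beauville and R. Donagi, \textit{La vari\'et\'e des droites d'une hypersurface cubique de dimension 4}, C. R. Acad. Sci. Paris 301 (1985).

\bibitem[CP00]{CP} F. Campana and T. Peternell, \textit{Holomorphic 2-forms on complex threefolds}, J. Algebraic Geom. 9 (2000).

\bibitem[CCN11]{CCN} D. Chen, I. Coskun and S. Nollet, \textit{Hilbert scheme of a pair of codimension two linear subspaces}, Comm. Algebra 39 (2011).

\bibitem[CG72]{CG} C. H. Clemens and P. Griffiths, \textit{The intermediate Jacobian of the cubic threefold}, Ann. of Math. 95 (1972).

\bibitem[Dan20]{Dang} N.-B. Dang, \textit{Degrees of iterates of rational maps on normal projective varieties}, Proc. Lond. Math. Soc. 121 (2020).

\bibitem[Del71]{Del} P. Deligne, \textit{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[DN11]{DN} T.-C. Dinh and V.-A. Nguy\^en, \textit{Comparison of dynamical degrees for semi-conjugate meromorphic maps}, Comment. Math. Helv. 86 (2011).

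\bibitem[Dru18]{Druel} S. Druel, \textit{A decomposition theorem for singular spaces with trivial canonical class of dimension at most five}, Invent. Math. 211 (2018).

\bibitem[Fal94]{Fal} G. Faltings, \textit{The general case of S. Lang's conjecture}, in Barsotti Symposium in Algebraic Geometry, Academic Press, 1994.

\bibitem[Has00]{Has} B. Hassett, \textit{Special cubic fourfolds}, Compos. Math. 120 (2000).

\bibitem[HT00]{HT} B. Hassett and Y. Tschinkel, \textit{Abelian fibrations and rational points on symmetric products}, Internat. J. Math. 11 (2000).

\bibitem[Hru04]{Hru} E. Hrushovski, \textit{The elementary theory of the Frobenius automorphisms}, arXiv:math/0406514.

\bibitem[JSXZ24]{JSXZ} J. Jia, T. Shibata, J. Xie and D.-Q. Zhang, \textit{Endomorphisms of quasi-projective varieties: towards Zariski dense orbit and Kawaguchi--Silverman conjectures}, Math. Res. Lett. 31 (2024).

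\bibitem[Kol96]{Kollar} J. Koll\'ar, \textit{Rational curves on algebraic varieties}, Springer, 1996.

\bibitem[LSV17]{LSV} R. Laza, G. Sacc\`a and C. Voisin, \textit{A hyper-K\"ahler compactification of the intermediate Jacobian fibration associated with a cubic 4-fold}, Acta Math. 218 (2017).

\bibitem[LLSvS17]{LLSvS} C. Lehn, M. Lehn, C. Sorger and D. van Straten, \textit{Twisted cubics on cubic fourfolds}, J. Reine Angew. Math. 731 (2017).

\bibitem[Mat20]{Mat} Y. Matsuzawa, \textit{On upper bounds of arithmetic degrees}, Amer. J. Math. 142 (2020).

\bibitem[MX24]{MX} Y. Matsuzawa and J. Xie, \textit{Arithmetic degree and its application to Zariski dense orbit conjecture}, arXiv:2409.06160.

\bibitem[NZ09]{NZ} N. Nakayama and D.-Q. Zhang, \textit{Building blocks of \'etale endomorphisms of complex projective manifolds}, Proc. Lond. Math. Soc. 99 (2009).

\bibitem[Sac23]{Sacca} G. Sacc\`a, \textit{Birational geometry of the intermediate Jacobian fibration of a cubic fourfold}, Geom. Topol. 27 (2023).

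\bibitem[Ser97]{Serre} J.-P. Serre, \textit{Lectures on the Mordell--Weil theorem}, 3rd ed., Vieweg, 1997.

\bibitem[Ter85]{Ter} T. Terasoma, \textit{Complete intersections with middle Picard number 1 defined over $\Q$}, Math. Z. 189 (1985).

\bibitem[Var18]{Var} Y. Varshavsky, \textit{Intersection of a correspondence with a graph of Frobenius}, J. Algebraic Geom. 27 (2018).

\bibitem[Voi92]{Voi92} C. Voisin, \textit{Sur la stabilit\'e des sous-vari\'et\'es lagrangiennes des vari\'et\'es symplectiques holomorphes}, in Complex Projective Geometry, Cambridge Univ. Press, 1992.

\bibitem[Voi04]{Voi04} C. Voisin, \textit{Intrinsic pseudo-volume forms and $K$-correspondences}, in The Fano Conference, Univ. Torino, 2004.

\bibitem[Voi16]{Voi16} C. Voisin, \textit{Remarks and questions on coisotropic subvarieties and 0-cycles of hyper-K\"ahler varieties}, in K3 Surfaces and Their Moduli, Progr. Math. 315, 2016.

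\bibitem[Xie24]{Xie} J. Xie, \textit{Algebraic dynamics and recursive inequalities}, arXiv:2402.12678.

\bibitem[Zha25]{Zhang} Y. Zhang, \textit{Hilbert scheme of a pair of skew lines on cubic hypersurfaces}, arXiv:2501.01682.

\end{thebibliography}

\end{document}
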